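\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\restate[3]{\medskip\par\noindent{\bf #1 \ref{#2}.} {\it #3}\par\medskip}
\newcommand\CC{\mathcal C}
\newcommand\TT{\mathcal T}
\newcommand\FF{\mathcal F}
\newcommand\NN{\mathcal N}
\newcommand\UU{\mathcal U}
\newcommand\EL{\mathcal{EL}}
\newcommand\ML{\mathcal{ML}}
\newcommand\PML{\mathcal{PML}}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Sph{\mathbb S}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\St{\operatorname{St}}
\newcommand\Tw{\operatorname{Tw}}
\newcommand\ep{\epsilon}

\begin{document}

\title{Dimension and connectivity of ending lamination spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

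\begin{abstract}
We show that the ending lamination space of a surface of genus $g\le 3$ with $p$ punctures is the N\"obeling space of dimension $3g+p-4$, as conjectured by Hensel and Przytycki. In every genus we find its exact connectivity, which rules out a competing conjecture of Gabai, and in genus at least three we lower the known bound on its dimension.
\end{abstract}

\maketitle

\section{Introduction}

Kleinian surface groups are classified by their end invariants \cite{ELC1,ELC2}, but the classification is not a parametrization. The invariants jump near groups with new parabolics, and the deformation space need not even be locally connected \cite{bromberg,magid}. Brock, Bromberg, Canary and Minsky \cite{BBCM} proved that the laminations among the end invariants do vary continuously. In particular, the totally degenerate groups without accidental parabolics in the boundary of a Bers slice form a copy of the space $\EL(S)$ of ending laminations, as Leininger and Schleimer had shown \cite{LS}. The topology of this part of the deformation space is thus the topology of $\EL(S)$, which is also the Gromov boundary of the curve complex \cite{klarreich}. In this article we identify that space in genus at most three, and determine its connectivity in general.

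Let $S=S_{g,p}$ be the oriented surface of genus $g$ with $p$ punctures, and suppose that
$$n=3g+p-4\ge 1.$$
Then $\PML(S)$ is a sphere of dimension $2n+1$. We obtain $\EL(S)$ from it by deleting the laminations that fail to cross some curve, and then forgetting measures. The \emph{N\"obeling space} $\nu^n$ is the set of points of $\R^{2n+1}$ with at most $n$ rational coordinates.

Hensel and Przytycki \cite{HP} proved that $\EL(S_{0,5})\cong\nu^1$ and conjectured that $\EL(S)\cong \nu^n$ in general. Gabai \cite{gabai} proved this for punctured spheres, and hence for $S_{1,2}$ and $S_{2,0}$, whose curve complexes are those of $S_{0,5}$ and $S_{0,6}$. He also proved that $\EL(S)$ is always $(n-1)$-connected and locally $(n-1)$-connected.

For higher genus Gabai proposed a different answer. The set deleted from $\PML(S)$ is a union of balls, one for each curve, whose nerve has the homotopy type of the curve complex. Alexander duality and Harer's theorem \cite{harer} then suggest that the first nonzero reduced homology of $\EL(S)$ should occur in degree
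$$m=\operatorname{vcd}(\Mod(S))-1,$$
and that $m$ should be its dimension. For $g\ge2$ this number is $4g-6$ if $p=0$ and $4g+p-5$ if $p>0$. It exceeds $n$ unless $g\le1$ or $S=S_{2,0}$.

\subsubsection*{Essential spheres}
Our first theorem shows that Gabai's connectivity theorem is sharp for every surface. The prediction from duality therefore fails whenever $m\neq n$.

\begin{theorem}\label{spheres}
For every $S$ there are maps $\Sph^n\to\EL(S)\to\Sph^n$ whose composition has odd degree. The first can be chosen with image in any given nonempty open set. In particular $\pi_n(\EL(S))$ and $H_n(\EL(S))$ are infinite, and $\EL(S)$ is not locally $n$-connected at any point.
\end{theorem}

Low genus cases of the nonvanishing are in \cite{gabai}. It follows from the theorem that the homotopy type of $\EL(S)$ determines $3g+p$.

All our results rest on one observation: complex conjugation on a real algebraic curve with real points preserves no ending lamination. The invariant measured laminations therefore form an $n$-sphere inside the deleted set. This sphere is not contained in finitely many of the deleted balls, and the nerve does not detect it.

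\subsubsection*{Dimension and homeomorphism type}
Gabai \cite{gabai} bounded the covering dimension of $\EL(S)$ by $m+1$ in positive genus (see also Bestvina--Bromberg \cite{BB}), and Hamenst\"adt \cite{hamenstadt} lowered the bound to $m$.

\begin{theorem}\label{dimension}
For every $S$,
$$n\le\dim\EL(S)\le n+\max\{g-3,0\}.$$
\end{theorem}

The upper bound is smaller than $m$ whenever $m\ne n$, and it is exact in genus at most three. In that range we obtain the homeomorphism type.

\begin{theorem}\label{nobeling}
If $g\le3$, then $\EL(S_{g,p})$ is homeomorphic to the N\"obeling space of dimension $3g+p-4$.
\end{theorem}

For example $S_{3,0}$, $S_{2,3}$, $S_{1,6}$ and $S_{0,9}$ have homeomorphic ending lamination spaces. We do not settle the Hensel--Przytycki conjecture for $g\ge4$. There Theorem \ref{spheres} shows that $\nu^n$ is the only N\"obeling space that can occur, but Theorem \ref{dimension} leaves a gap of $g-3$.

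\begin{corollary}\label{bers}
The totally degenerate groups without accidental parabolics in the boundary of a Bers slice for $S$ form a space which is $(n-1)$-connected and not $n$-connected. If $g\le 3$ it is homeomorphic to $\nu^n$.
\end{corollary}

\subsubsection*{Outline of the paper}
Section \ref{back} reviews the curve complex, the thick part of Teichm\"uller space and the map that forgets a puncture. Section \ref{real} studies reflections and their fixed sets in Teichm\"uller space. Its main point is that Broaddus's generator for the homology of the curve complex lies in such a fixed set, and that the fixed set has bounded projection to the curve complex.

In Section \ref{sec spheres} we deduce Theorem \ref{spheres} from the Borsuk--Ulam theorem. In Section \ref{sec dim} we prove Theorem \ref{dimension} by a vanishing theorem for the cohomology of the mapping class group. In Section \ref{sec nob} we verify the remaining axiom for N\"obeling spaces and prove Theorem \ref{nobeling} and Corollary \ref{bers}.

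\section{Background}\label{back}

We set $\xi=3g-3+p=n+1$. In inductions we allow $\xi=1$, in which case the curve complex is the Farey graph.

\subsection{Curve complexes and laminations}

Let $\CC=\CC(S)$ be the curve complex and $\TT=\TT(S)$ the Teichm\"uller space, a cell of real dimension $2\xi$. Let $\pi:\TT\to\CC$ select a shortest curve. We write $d$ for distance in the $1$-skeleton of $\CC$, and also for its pullback to $\TT$. The $r$-neighborhood of $W\subset\TT$ for this pseudometric is $\NN_r(W)$.

Masur and Minsky \cite{MM} proved that $\CC$ is hyperbolic and that $\pi$ is coarsely Lipschitz for the Teichm\"uller metric. They also proved that $\pi$ takes each Teichm\"uller segment to within uniformly bounded Hausdorff distance of a geodesic. Bowditch \cite{bowditch} proved that $\Mod(S)$ acts \emph{acylindrically}: for each $r$ there are $L$ and $N$ such that, if $d(a,b)\ge L$, then at most $N$ elements move both $a$ and $b$ by at most $r$.

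Fix $Y_0\in\TT$. Teichm\"uller rays from $Y_0$ give polar coordinates $\TT\setminus\{Y_0\}=\PML\times(0,\infty)$ and a compactification $\TT\cup\PML$. Let $\theta$ be the projection to the first coordinate. Let $\FF\subset\PML$ be the set of minimal filling laminations, and let $\phi:\FF\to\EL=\EL(S)$ forget the measure.

\begin{theorem}[Klarreich \cite{klarreich}]\label{klar}
The Gromov boundary of $\CC$ is $\EL$. If $Y_i\to\lambda\in\FF$, then $\pi(Y_i)\to\phi(\lambda)$. If $\pi(Y_i)\to\zeta\in\EL$, then every accumulation point of $\{Y_i\}$ lies in $\phi^{-1}(\zeta)$.
\end{theorem}

It follows that $\phi$ is a closed map. Each fiber is the compact, contractible set of projective measures on one lamination. The space $\EL$ is separable and completely metrizable, and each of its points is the endpoint of a geodesic ray from any vertex \cite{ELC1}.

\begin{theorem}[Gabai \cite{gabai}]\label{gab}
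The space $\EL$ is finite dimensional, $(n-1)$-connected and locally $(n-1)$-connected.
\end{theorem}

We use the characterization of $\nu^n$ due to Nag\'orko \cite{nagorko}, Ageev \cite{ageev} and Levin \cite{levin}, in the form applied in \cite{HP,gabai}. A space $E$ has the \emph{locally finite $n$-discs property} if, for every open cover $\UU$ and every sequence of maps $f_i:I^n\to E$, there are maps $f_i':I^n\to E$ such that
\begin{itemize}
\item for all $i$ and $t$, the points $f_i(t)$ and $f_i'(t)$ lie in a common member of $\UU$, and
\item the family $\{f_i'(I^n)\}$ is locally finite.
\end{itemize}

\begin{theorem}\label{characterization}
A separable, completely metrizable space is homeomorphic to $\nu^n$ if it is $n$-dimensional, $(n-1)$-connected, locally $(n-1)$-connected, and has the locally finite $n$-discs property.
\end{theorem}

\subsection{The thick part and the Steinberg module}\label{thick}

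Fix $\ep>0$ so small that any curve crossing a geodesic of length at most $2\ep$ has length greater than $2\ep$. Let $X\subset\TT$ be the set where every curve has length at least $\ep$. The following facts are standard \cite{harer,JW}.

There is a vector field on $\TT$, invariant under the extended mapping class group, along which $\log\ell_\alpha$ decreases at unit speed wherever $\ell_\alpha\le\ep$. Its flow $\varphi_t$ identifies $\partial X\times[0,\infty)$ with the closure of $\TT\setminus X$. So $X$ is a contractible manifold with boundary, and there is an equivariant deformation retraction $\mathsf r:\TT\to X$ whose tracks have uniformly bounded $d$-diameter.

For a multicurve $\sigma$, let $T_\sigma$ be the set where each component of $\sigma$ has length at most $\ep$. This set is Weil--Petersson convex \cite{wolpert}, so the nerve theorem gives an equivalence $\partial X\simeq\CC$.

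We write $G$ for a torsion-free subgroup of finite index in $\Mod(S)$. It acts freely and cocompactly on $X$, and we fix a $G$-invariant triangulation of $X$.

Suppose that $S$ is closed, and put $h=2g-2$. Harer \cite{harer} proved that $\CC$ is homotopy equivalent to a wedge of $h$-spheres and that $G$ has cohomological dimension $4g-5$. The \emph{Steinberg module} is $\St=H_h(\CC)=H_{h+1}(X,\partial X)$. For every $G$-module $M$, Poincar\'e--Lefschetz duality gives
\begin{equation}\label{duality}
H^{4g-5}(G;M)\cong H_{h+1}(X/G,\partial X/G;M)\cong \St\otimes_G M .
\end{equation}

Let $a_1,\dots,a_{2g}$ be a \emph{chain}: consecutive curves cross once and the others are disjoint. For a nonempty proper subset $J\subset\{1,\dots,2g\}$, let $\sigma_J$ be the multicurve bounding the subsurface filled by $\{a_j\}_{j\in J}$. If $J\subset J'$, then $\sigma_J$ and $\sigma_{J'}$ do not cross. Sending the barycenter of the face $J$ to the barycenter of $\sigma_J$ therefore defines a map
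$$\beta:\Sph^h=\partial\Delta^{2g-1}\to\CC .$$

\begin{theorem}[Broaddus \cite{broaddus}; see also \cite{BBM}]\label{broad}
The class of $\beta$ generates $\St$ as a $\Mod(S)$-module.
\end{theorem}

\subsection{Forgetting a puncture}\label{forget}

Every surface is obtained from $S_{0,4}$, $S_{1,1}$ or a closed surface of genus at least two by adding punctures one at a time. Suppose that $S$ is obtained from $S'$ in this way. We mark objects belonging to $S'$ with a prime. We choose $G'$ to fix each puncture, and take $G$ to be its full preimage in the pure mapping class group of $S$. This gives the Birman sequence
$$1\to\pi_1(S')\to G\to G'\to1 .$$

The forgetful map $\TT\to\TT'$ is a bundle whose fiber over $Y$ is the universal cover $\widetilde Y$, on which $\pi_1(S')$ acts by deck transformations \cite{bersfiber}. We write points of $\TT$ as $(Y,x)$ with $x\in\widetilde Y$. For $Y,Z\in\TT'$, let $f_{Y,Z}:\widetilde Y\to\widetilde Z$ be the lift of the Teichm\"uller map determined by the markings. It is equivariant and depends continuously on $Y$ and $Z$.

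The next lemma uses a flat version of the embeddings of curve complexes in \cite{KLS,LMS}.

\begin{lemma}\label{transport}
There is $A=A(S)$ such that, for all $Y$, $Z$ and $x$,
$$d\big((Y,x),(Z,f_{Y,Z}(x))\big)\le A\,d(Y,Z)+A .$$
\end{lemma}

\begin{proof}
Let $q$ be the unit area quadratic differential of the Teichm\"uller map from $Y$ to $Z$. Choose a $q$-geodesic representative for each curve $\alpha$ on $S'$. Since $\pi$ is coarsely Lipschitz, we may move $x$ slightly so that it lies on none of these countably many geodesics.

A small perturbation of the representative of $\alpha$ is then a curve $\hat\alpha$ on $S$. Two flat geodesics can be perturbed into minimal position, so $i(\hat\alpha_1,\hat\alpha_2)=i(\alpha_1,\alpha_2)$. Hence $\alpha\mapsto\hat\alpha$ is uniformly Lipschitz.

The curve $\alpha=\pi(Y)$ has bounded extremal length, and so bounded $q$-length. Thus both $\hat\alpha$ and $\pi(Y,x)$ have bounded $q$-length on $(Y,x)$. A unit area flat surface contains an essential annulus of definite width \cite{MM}, and both curves cross its core a bounded number of times. They are therefore a bounded distance apart.

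The Teichm\"uller map is affine and takes flat geodesics to flat geodesics. So the same argument puts $\widehat{\pi(Z)}$ within bounded distance of $\pi(Z,f_{Y,Z}(x))$.
\end{proof}

\section{Reflections and real loci}\label{real}

A \emph{reflection} is an orientation-reversing involution $\iota$ of $S$ whose fixed set contains an essential closed curve or an arc joining distinct punctures.

Every $S$ has one. In genus zero, use complex conjugation with the punctures on the real line. In positive genus, use complex conjugation on
\begin{equation}\label{hyperelliptic}
y^2=(x-e_1)\cdots(x-e_{2g+2}),\qquad e_1<\dots<e_{2g+2},
\end{equation}
with all punctures placed on one of the $g+1$ real ovals.

\begin{lemma}\label{free}
A reflection fixes no point of $\EL$.
\end{lemma}

\begin{proof}
Choose a hyperbolic metric for which $\iota$ is an isometry, and let $c$ be a fixed geodesic. Suppose that a minimal filling geodesic lamination is invariant. It crosses $c$, and each leaf is dense, so some leaf meets $c$ transversely at two distinct points. The involution preserves this leaf, fixes both points and reverses direction at each. A leaf of an ending lamination is a line, and a line has no such isometry.
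\end{proof}

The \emph{real locus} of $\iota$ is its fixed set $\TT^\iota$ in $\TT$. By Teichm\"uller's theorem it is a closed submanifold homeomorphic to $\R^\xi$, parametrized by the real quadratic differentials at any of its points. The flow $\varphi_t$ preserves it. So $X^\iota=X\cap\TT^\iota$ is a contractible $\xi$-manifold with boundary $\partial X\cap\TT^\iota$.

Only finitely many conjugates of $\iota$ have a fixed point in a given compact set. Hence the centralizer of $\iota$ in $G$ acts cocompactly on $X^\iota$. It preserves the isotopy class of the fixed set of $\iota$ in $S$.

\begin{lemma}\label{real locus}
Let $S$ be closed, and let $\iota$ be complex conjugation on the curve \eqref{hyperelliptic}.
\begin{enumerate}
\item The real locus $\TT^\iota$ is $d$-bounded.
\item There is a map $b:\Sph^h\to\partial X^\iota$ whose class generates $H_h(\partial X)=\St$ as a $\Mod(S)$-module.
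\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y\in\TT^\iota$, realize $\iota$ by an isometry of $Y$, and let $\alpha$ be a shortest geodesic. Each point of $\alpha$ on an oval lies in $\alpha\cap\iota\alpha$. If $\alpha\ne\iota\alpha$, then these two shortest geodesics meet at most once. If $\alpha=\iota\alpha$, then $\alpha$ is an oval or contains at most two fixed points. In every case $\alpha$ crosses the ovals at most twice, so it is a bounded distance from them.

(2) The preimages $a_j$ of the intervals $[e_j,e_{j+1}]$, $1\le j\le 2g$, form a chain of $\iota$-invariant curves. So each multicurve $\sigma_J$ is invariant. For a simplex $\tau=(J_0\subset\dots\subset J_k)$ of the barycentric subdivision of $\partial\Delta^{2g-1}$, put $\sigma(\tau)=\bigcup_i\sigma_{J_i}$.

The set $T_{\sigma(\tau)}\cap\TT^\iota$ is convex. It is nonempty, since it contains the Weil--Petersson midpoint of $Y$ and $\iota Y$ for any $Y\in T_{\sigma(\tau)}$. Subdivide once more, and induct over skeleta to construct a map that sends each simplex $\tau_0\subset\dots\subset\tau_l$ into $T_{\sigma(\tau_0)}\cap\TT^\iota$. This map corresponds to $\beta$ under the nerve equivalence. Let $b$ be its composition with $\mathsf r$, and apply Theorem \ref{broad}.
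\end{proof}

\section{Essential spheres}\label{sec spheres}

\restate{Theorem}{spheres}{For every $S$ there are maps $\Sph^n\to\EL(S)\to\Sph^n$ whose composition has odd degree. The first can be chosen with image in any given nonempty open set. In particular $\pi_n(\EL(S))$ and $H_n(\EL(S))$ are infinite, and $\EL(S)$ is not locally $n$-connected at any point.}

We make both maps equivariant for a reflection on $\EL$ and the antipodal map on $\Sph^n$. Theorem \ref{gab} provides the first. The second records the direction in which a lamination fails to be symmetric.

\begin{proof}
Fix a reflection $\iota$ and a point $Y\in\TT^\iota$. For $\lambda\in\ML$, let $D\lambda\in T_Y^*\TT$ be the differential of the length function of $\lambda$. The map $D$ is continuous and injective \cite{kerckhoff,kerckhoff2,thurston}. It commutes with $\iota$, and it is additive on measures with a common support.

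The $(-1)$-eigenspace $E$ of $\iota$ on $T_Y^*\TT$ has dimension $\xi=n+1$. Give it an inner product, and define
$$v:\ML\to E,\qquad v(\lambda)=D\lambda-D(\iota\lambda).$$
Then $v(\iota\lambda)=-v(\lambda)$. By Lemma \ref{free}, $v(\lambda)\ne0$ when $\lambda$ is minimal and filling.

Identify $\PML$ with the laminations of length one on $Y$. For $\zeta\in\EL$, the set $v(\phi^{-1}\zeta)$ is compact and convex and does not contain $0$. So
$$P(\zeta)=\{w\in E:\langle w,v(\lambda)\rangle>0\text{ for all }\lambda\in\phi^{-1}\zeta\}$$
is a nonempty convex cone which does not contain $0$, and $P(\iota\zeta)=-P(\zeta)$.

Since $\phi$ is closed, the set of $\zeta$ with $w\in P(\zeta)$ is open for each $w$. A partition of unity now gives a continuous choice $w(\zeta)\in P(\zeta)$. The vector $w(\zeta)-w(\iota\zeta)$ also lies in $P(\zeta)$. Normalizing it gives a map
$$u:\EL\to\Sph^n,\qquad u(\iota\zeta)=-u(\zeta).$$

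Since $\EL$ is $(n-1)$-connected, we can build a map $s:\Sph^n\to\EL$ with $s(-z)=\iota s(z)$, one hemisphere at a time. The composition $u\circ s$ is odd, so it has odd degree by the Borsuk--Ulam theorem.

Finally, let $O\subset\EL$ be open and nonempty. The space $\EL$ is not compact, so $s$ is not onto. Pairs of fixed points of pseudo-Anosov classes are dense in $\EL\times\EL$. We may therefore choose such a class $\psi$ with attracting point in $O$ and repelling point outside the image of $s$. For large $N$, the maps $\psi^N s$ and $u\psi^{-N}$ have the required properties.
\end{proof}

\section{Bounding the dimension}\label{sec dim}

\restate{Theorem}{dimension}{For every $S$, $\ n\le\dim\EL(S)\le n+\max\{g-3,0\}$.}

Bestvina and Mess \cite{BM} computed the dimension of the boundary of a hyperbolic group from cohomology with compact supports. We follow their idea, with $d$-bounded sets in place of compact ones. Modules of functions with bounded support are acyclic on reducible subgroups, and this makes the cohomology of $G$ vanish below its cohomological dimension. Real loci remove the top degree for a closed surface. Each puncture then raises the bound by only one, whereas the first puncture raises the cohomological dimension by two.

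\subsection{A vanishing theorem}

Call a subgroup of $G$ \emph{small} if it has type $FP_\infty$ and preserves a nonempty multicurve. The trivial subgroup is small. Call a $G$-module $M$ \emph{admissible} if $H^q(H;M)=0$ for all $q>0$ and all small $H$. Let $c(S)$ be the least $c\ge1$ such that $H^q(G;M)=0$ for all $q>c$ and all admissible $M$.

\begin{lemma}\label{closed vanishing}
If $S$ is closed and $g\ge3$, then $c(S)\le 4g-6$.
\end{lemma}

\begin{proof}
Let $M$ be admissible. By \eqref{duality} we must show that $\St\otimes_G M=0$. This group is generated by the elements $\gamma[b]\otimes x$ with $\gamma\in\Mod(S)$ and $x\in M$. After replacing $\iota$ by $\gamma\iota\gamma^{-1}$ and $b$ by $\gamma b$, it suffices to consider $[b]\otimes x$.

Let $H$ be the subgroup of $G$ that centralizes $\iota$ and preserves the orientation of $X^\iota$. It is small, since it preserves the ovals and $X^\iota/H$ is compact and aspherical.

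The sphere $b$ bounds a chain in $X^\iota$. Therefore $[b]\otimes x$ lies in the image of
$$H_{h+1}(X^\iota/H,\partial X^\iota/H;M)\cong H^{\xi-h-1}(H;M)=H^{g-2}(H;M).$$
The last group is zero because $g>2$.
\end{proof}

\begin{lemma}\label{puncture vanishing}
If $S$ is obtained from $S'$ by adding a puncture, then $c(S)\le c(S')+1$.
\end{lemma}

\begin{proof}
Let $M$ be an admissible $G$-module. Let $H'\le G'$ be small, preserving a multicurve $\sigma$, and let $H\le G$ be its preimage.

The group $H$ acts on the tree dual to the lifts of $\sigma$ to the universal cover of $S'$ (compare \cite{KLS}). We subdivide to remove inversions. A vertex determines a multicurve on $S$: we place the new puncture in the corresponding complementary region of $\sigma$, or between two parallel copies of the corresponding component. The stabilizer of the vertex preserves this multicurve.

Each vertex or edge stabilizer is an extension of a finite index subgroup of $H'$ by a finitely generated free group, and so is small. The exact sequence for a group acting on a tree now gives
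\begin{equation}\label{tree}
H^q(H;M)=0\qquad\text{for } q\ge2 .
\end{equation}

Take an injective resolution $I^\bullet$ of $M$, and let $J^\bullet$ be its subcomplex of $\pi_1(S')$-invariants. This is a complex of injective $G'$-modules. By \eqref{tree} with $H'$ trivial, it is exact in degrees at least two. So $J^1\to J^2\to\cdots$ is an injective resolution of $M'=\ker(J^1\to J^2)$.

It follows that $H^q(H';M')=H^{q+1}(H;M)$ for $q\ge1$, for every subgroup $H'\le G'$ with preimage $H$. By \eqref{tree}, $M'$ is admissible. Taking $H'=G'$ completes the proof.
\end{proof}

For $S_{0,4}$, $S_{1,1}$ and $S_{2,0}$, the cohomological dimension of $G$ is $\xi$. The two lemmas therefore give, for every $S$,
\begin{equation}\label{c bound}
c(S)\le\xi+\max\{g-3,0\}.
\end{equation}

\subsection{From cochains to covers}

From now on, cohomology of spaces is \v Cech cohomology with integer coefficients.

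\begin{lemma}\label{restriction}
Let $j\ge c(S)$. There is $C$ such that, for every $W\subset\TT$ and every open set $O\supset\NN_C(W)$, the restriction $H^j(O)\to H^j(W)$ is zero.
\end{lemma}

\begin{proof}
We first show that there is $C_0$ such that every simplicial $(j+1)$-cocycle $z$ on $X$ is the coboundary of a cochain supported in $\NN_{C_0}(\operatorname{supp}z)$.

Fix a vertex $o\in\CC$, and for each such $z$ put $B_z=\pi(\operatorname{supp}z)$. Let $M$ consist of the families $(f_z)$ of functions $f_z:G\to\Z$ for which there is a single $r$ with
$$\operatorname{supp}f_z\subset\{\gamma: d(\gamma o,B_z)\le r\}\qquad\text{for all } z .$$
The group $G$ acts on $M$ by right translation.

Suppose that $H$ is small and preserves $\sigma$. Replacing $o$ by $\sigma$ in the definition does not change $M$, and it makes each set on the right a union of cosets $\gamma H$. So, as an $H$-module, $M$ is an increasing union of coinduced modules. Since $H$ has type $FP_\infty$, its cohomology commutes with such unions \cite{brown}. Hence $M$ is admissible.

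An equivariant cochain on $X$ with values in $M$ is a family of integer cochains, indexed by the $z$, each supported within a common distance of $\operatorname{supp}z$. The family of all $z$ is an equivariant cocycle. It is a coboundary because $H^{j+1}(G;M)=0$, and this gives $C_0$.

Now let $X_1$ be the union of the closed simplices of $X$ that meet $\mathsf r(W)$. Let $X_2$ be the union of those that meet $\NN_{C_1}(X_1)$, where $C_1$ exceeds $C_0$ by more than twice the $d$-diameter of any simplex. If $C$ is large, then $O$ contains $X_2$ and the tracks of the points of $W$ under the retraction. The inclusion $W\to O$ then factors up to homotopy through $X_1\subset X_2$.

Let $a$ be a $j$-cocycle on $X_2$, extended by zero to $X$. Then $\delta a$ vanishes on $X_2$, so $\delta a=\delta a'$ for some $a'$ vanishing on $X_1$. The cocycle $a-a'$ is a coboundary, since $X$ is contractible, and it agrees with $a$ on $X_1$.
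\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Theorem \ref{spheres} shows that $H^n(\EL)\ne0$, which gives the lower bound.

For the upper bound, by \eqref{c bound} it is enough to prove $\dim\EL\le c(S)-1$. The space $\EL$ is metrizable and finite dimensional. By Alexandrov's theorem, in Dowker's form for noncompact spaces \cite{dowker}, it suffices to show that $H^j(\EL,F)=0$ for every closed $F$ and every $j\ge c(S)$.

Put $\widetilde F=\phi^{-1}(F)$. The Vietoris--Begle theorem gives $H^j(\EL,F)\cong H^j(\FF,\widetilde F)$. By tautness, any class $\alpha$ in this group is the restriction of a class $\hat\alpha\in H^j(U,V)$, where $U\supset\FF$ and $V\supset\widetilde F$ are open in $\PML$ and $V\subset U$. (See \cite[Chapter 6]{spanier} for both facts.)

Let $W_1=\{Y_0\}\cup\theta^{-1}(\widetilde F)$, a contractible cone. Let $C$ be the constant of Lemma \ref{restriction}. Choose $C'$ so that, for any set $W$, the open Teichm\"uller $1$-neighborhood of $\NN_C(W)$ lies in $\NN_{C'}(W)$.

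We claim that each $\lambda\in\FF$ has a neighborhood in $\FF$ such that, for $\mu$ in that neighborhood and $t$ uniformly large, the set $B=\NN_{C'}(\{(\mu,t)\})$ satisfies
\begin{equation}\label{far}
B\subset\theta^{-1}(U),\qquad B\cap\NN_{C'}(W_1)\subset\theta^{-1}(V).
\end{equation}
To see this, let $(\mu_i,t_i)\to\lambda$. By Theorem \ref{klar}, a sequence at bounded $d$-distance from this one can accumulate only on the fiber of $\phi$ through $\lambda$. That fiber lies in $U$, and it lies in $V$ if $\lambda\in\widetilde F$. If $\lambda\notin\widetilde F$, the fiber is disjoint from the closure of $\widetilde F$, so no such sequence lies in $W_1$. This proves the claim.

A partition of unity gives a continuous function $t:\FF\to[1,\infty)$ such that \eqref{far} holds at every point of its graph $W_2$. The sets $W_1$ and $W_2$ are closed in $W=W_1\cup W_2$, and $W_1$ is contractible. Thus
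\begin{equation}\label{cone}
H^j(\FF,\widetilde F)\cong H^j(W_2,W_1\cap W_2)\cong H^j(W,W_1)\cong H^j(W).
\end{equation}

Choose open sets $O_i$ with $\NN_C(W_i)\subset O_i\subset\NN_{C'}(W_i)$. By \eqref{far}, $\theta$ maps $(O_2,O_1\cap O_2)$ to $(U,V)$. So $\theta^*\hat\alpha$ defines a class in
$$H^j(O_2,O_1\cap O_2)\cong H^j(O_1\cup O_2,O_1),$$
and hence a class in $H^j(O_1\cup O_2)$. Its restriction to $W$ is the image of $\alpha$ under \eqref{cone}. By Lemma \ref{restriction} this restriction is zero, so $\alpha=0$.
\end{proof}

\section{Locally finite families of discs}\label{sec nob}

\restate{Theorem}{nobeling}{If $g\le3$, then $\EL(S_{g,p})$ is homeomorphic to the N\"obeling space of dimension $3g+p-4$.}

In view of Theorems \ref{gab}, \ref{characterization} and \ref{dimension}, only the locally finite $n$-discs property remains. We approximate a disc in $\EL$ by a disc in $X$ that lies far out in the curve complex. We then push this disc out of a large compact subset of $X$, moving it only a bounded distance in $\CC$. Finally we return it to $\EL$ by an equivariant map, and acylindricity controls the result. The middle step is the one that needs $g\le3$, and we begin with it.

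\subsection{Escaping families}

For compact $P$, call a map $P\times[0,\infty)\to\TT$ \emph{escaping} if it is proper, its image is $d$-bounded, and its image is precompact in moduli space. An \emph{escape} for a $G$-space $Z$ is an equivariant map $\Theta:Z\times[0,\infty)\to\TT$ which is escaping over every compact subset of $Z$. Escapes pull back under equivariant maps.

Our first example is a twist flow. Fix a continuous $\chi:(0,\infty)\to[0,1]$ that equals $1$ on $(0,\ep]$ and $0$ on $[2\ep,\infty)$. For $Y\in\partial X$, let $\Tw_t(Y)$ be obtained by twisting to the left a distance $t\chi(\ell_\alpha(Y))$ along each curve $\alpha$. This changes neither the set of curves of length less than $2\ep$ nor their lengths. So $\Tw$ is a flow on $\partial X$ with uniformly $d$-bounded orbits. It commutes with $\Mod(S)$, and any reflection satisfies
\begin{equation}\label{reverse}
\iota\circ\Tw_t=\Tw_{-t}\circ\,\iota .
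\end{equation}

If a curve $\alpha'$ crosses a curve of length $\ep$ on $Y$, then $\ell_{\alpha'}(\Tw_tY)\ge|t|-\ell_{\alpha'}(Y)$. Hence $\Tw$ is a proper action of $\R$, and $(Y,t)\mapsto\Tw_t(Y)$ is an escape for $\partial X$.

\begin{lemma}\label{closed escape}
If $S$ is closed and $g\ge3$, then some $h$-connected $G$-space has an escape.
\end{lemma}

\begin{proof}
Let $\iota$ and $b$ be as in Lemma \ref{real locus}. Attach an $(h+1)$-cell to $\partial X$ along $\gamma b$ for each $\gamma\in\Mod(S)$. Since $\partial X$ is $(h-1)$-connected, the Hurewicz theorem shows that the resulting $G$-space is $h$-connected. It suffices to extend the map $(z,t)\mapsto\Tw_t(b(z))$ to an escaping map on $D^{h+1}\times[0,\infty)$, because we may then translate this extension to the other cells.

Define $\rho:\TT\to X$ to be the identity on $X$, and put $\rho(\varphi_tY)=\Tw_t(Y)$ for $Y\in\partial X$ and $t\geq 0$. This map is continuous and moves points a uniformly bounded $d$-distance.

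We claim that $\rho$ is proper on $\TT^\iota$. Suppose that $Y\in\partial X^\iota$ and that $Y'=\Tw_t(Y)$ lies in a given compact set $K$. By \eqref{reverse},
$$\Tw_{-2t}(Y')=\iota Y'\in\iota K .$$
Since $\Tw$ is proper, $t$ is bounded. Hence $\varphi_tY$ lies in a compact set, as claimed.

Now $(z,t)\mapsto\varphi_t(b(z))$ is a proper map from $\Sph^h\times[0,\infty)$ to $\TT^\iota\cong\R^\xi$. Since $g\ge3$ we have $h<\xi-1$, so $\pi_h(\Sph^{\xi-1})=0$. Extending the direction and the norm separately, we obtain a proper extension
$$B:D^{h+1}\times[0,\infty)\to\TT^\iota .$$
Then $\rho\circ B$ is proper and takes values in $X$. Its image is $d$-bounded by Lemma \ref{real locus}(1), and it has the required boundary values.
\end{proof}

\begin{lemma}\label{puncture escape}
Let $S$ be obtained from $S'$ by adding a puncture, and let $k\ge0$. If some nonempty $(k-1)$-connected $G'$-space has an escape, then some $k$-connected $G$-space has an escape.
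\end{lemma}

\begin{proof}
Let $\Theta'$ be an escape for such a space $Z'$, and write $Y_{z,t}=\Theta'(z,t)$. Let $Z_0$ be the pullback of the bundle $\TT\to\TT'$ by the map $z\mapsto Y_{z,0}$. It is a $(k-1)$-connected $G$-space, since the fibers are contractible. Define
$$\Theta_0((z,x),t)=\big(Y_{z,t},\,f_{Y_{z,0},Y_{z,t}}(x)\big).$$
Over a compact subset of $Z_0$ this map is proper, because its projection to $\TT'$ is proper. Its image there is $d$-bounded by Lemma \ref{transport}.

If $S'$ has punctures, the image may fail to be precompact in moduli space. To correct this, let $\kappa:\TT\to\TT$ move $x$ geodesically back to the horocycle of length one whenever $x$ lies deeper in a cusp. During this motion, the annulus between the horocycles of lengths one and two surrounds both $x$ and the puncture. So its core has bounded extremal length, and $\kappa$ moves points a bounded $d$-distance. If $S'$ is closed, let $\kappa$ be the identity. In both cases $\kappa\Theta_0$ is an escape for $Z_0$.

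Attach a free $G$-orbit of $(k+1)$-cells to $Z_0$ along each map $e:\Sph^k\to Z_0$. The resulting space is $k$-connected. We must extend the escape over the cell $D$ attached by $e$.

Since $\TT$ is contractible, $\Theta_0(e(\cdot),0)$ extends to a map $E:D\to\TT$. Let $\psi\in\pi_1(S')\subset G$ push the new puncture around an essential simple loop. This class has infinite order and fixes a curve on $S$.

In each fiber, move every point $x$ along the broken geodesic through $x,\psi x,\psi^2x,\dots$, reaching $\psi^lx$ at time $l$. This gives homotopies $e_s$ and $E_s$, for $s\ge0$, with
$$e_{s+1}=\psi e_s,\qquad E_{s+1}=\psi E_s,\qquad E_s|_{\Sph^k}=\Theta_0(e_s(\cdot),0).$$

Let $\widehat D$ be $D$ with the collar $\Sph^k\times[0,\infty)$ attached along its boundary. Define a map $\widehat D\times[0,\infty)\to\TT$ by
$$(y,s)\mapsto\kappa E_s(y)\ \ \text{for } y\in D,\qquad
((y,t),s)\mapsto\kappa\Theta_0(e_s(y),t)\ \ \text{on the collar}.$$
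This map is proper. If $t\to\infty$, its projection to $\TT'$ leaves every compact set. If $t$ stays bounded and $s\to\infty$, its values lie in the translates of a fixed compact set by high powers of $\psi$.

Its image is the union of the $\psi^l$-translates of the image of $\widehat D\times[0,1]$. The latter is $d$-bounded and precompact in moduli space. Since $\psi$ fixes a curve, the whole image has both properties.

Finally, $\widehat D\times[0,\infty)$ and $D\times[0,\infty)$ are half-spaces with the same boundary $\widehat D$. A homeomorphism between them that is the identity on $\widehat D$ converts our map into the required extension.
\end{proof}

\begin{proposition}\label{push}
If $g\le3$, there are a constant $C$ and a map $\Theta:X^{(n)}\times[0,\infty)\to X$ on the $n$-skeleton which is proper over each simplex and satisfies $d(\Theta(y,t),y)\le C$ for all $y$ and $t$.
\end{proposition}

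\begin{proof}
We first find a nonempty $(n-1)$-connected $G$-space with an escape. For $S_{0,4}$ and $S_{1,1}$ we have $n=0$, and for $S_{2,0}$ we have $n=h=2$. In these cases we use $\partial X$. For $S_{3,0}$ we have $n=5=h+1$, and we use Lemma \ref{closed escape}. Each added puncture raises $n$ by one, so Lemma \ref{puncture escape} covers the remaining cases.

Since $G$ acts freely on $X$, there is an equivariant map from $X^{(n)}$ to this space. Pull back the escape and compose it with $\mathsf r$, which is proper on closed sets that are precompact in moduli space. The constant $C$ exists because there are finitely many orbits of simplices.
\end{proof}

\subsection{Returning to the boundary}

Fix a vertex $o\in\CC$, and write $(\cdot|\cdot)$ for the Gromov product at $o$. Choose an integer $\delta$ such that $(a|c)\ge\min\{(a|b),(b|c)\}-\delta$ on $\CC\cup\EL$. We write $O(\delta)$ for constants that depend only on the hyperbolicity of $\CC$.

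\begin{lemma}\label{shadows}
Let $K\subset\EL$ be compact.
\begin{enumerate}
\item For each $C$ there is $L$ with the following property. For every vertex $x$, all but finitely many $\gamma\in G$ with $d(\gamma o,x)\le C$ satisfy
$$(\gamma\zeta|x)\ge d(o,x)-L\qquad\text{for all }\zeta\in K .$$
\item If $\gamma_i\in G$ are distinct, $\{\gamma_io\}$ is bounded and $\zeta_i\in K$, then $\{\gamma_i\zeta_i\}$ does not converge in $\EL$.
\end{enumerate}
\end{lemma}

\begin{proof}
By acylindricity, for each $r$ there is $L(r)$ with this property: if $d(o,y)\ge L(r)$, then for any vertices $x$ and $y'$, only finitely many $\gamma$ satisfy both $d(\gamma o,x)\le r$ and $d(\gamma y,y')\le r$.

(1) Put $r=2C+O(\delta)$. By compactness there is a finite set $B$ of vertices at distance $L(r)$ from $o$ such that every ray from $o$ to a point of $K$ passes within $O(\delta)$ of a member of $B$. Take $L=L(r)+C+O(\delta)$.

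Suppose that the inequality fails for $\gamma$ and $\zeta$. Then the ray from $\gamma o$ to $\gamma\zeta$ follows a fixed geodesic from $x$ to $o$ for a distance at least $L(r)$. So $\gamma$ takes some $y\in B$ to within $r$ of the vertex $y'$ of that geodesic at distance $L(r)$ from $x$. Only finitely many $\gamma$ do this.

(2) Suppose that $\gamma_i\zeta_i\to\zeta'$ and $d(\gamma_io,o)\le C$. We may assume that $\zeta_i\to\zeta\in K$. Put $r=2C+O(\delta)$, and let $y$ and $y'$ lie at distance $L(r)$ along rays from $o$ to $\zeta$ and $\zeta'$. Then $d(\gamma_iy,y')\le r$ for all large $i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nobeling}]
Since $\EL$ is $(n-1)$-connected, there is a $G$-equivariant map $\Psi:X^{(n)}\to\EL$. Let $Q$ be a finite subcomplex whose translates cover $X^{(n)}$, and put $K=\Psi(Q)$.

Let an open cover $\UU$ and maps $f_i:I^n\to\EL$ be given. For $\zeta\in\EL$, let $R(\zeta)$ be the least integer $R\ge0$ such that $\{\eta:(\eta|\zeta)\ge R\}$ lies in a member of $\UU$. Applying the defining inequality for $\delta$ twice gives
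\begin{equation}\label{R}
(\eta|\zeta)\ge R(\zeta)+2\delta\quad\Longrightarrow\quad |R(\eta)-R(\zeta)|\le\delta .
\end{equation}

Let $A$ be a large integer, to be chosen below. Let $x(\zeta)$ be the vertex at distance $R(\zeta)+A$ along a ray from $o$ to $\zeta$. By \eqref{R}, each point of $\EL$ has a neighborhood whose image under $x$ has diameter $O(\delta)$. The constants $C_1,\dots,C_4$ below do not depend on $A$, $\UU$ or the maps $f_i$.

\medskip\noindent\emph{Approximating in $X$.}
A sphere in $X$ of bounded $d$-diameter bounds a disc in $X$ of bounded $d$-diameter: cone it off by Teichm\"uller geodesics and apply $\mathsf r$.

Triangulate $I^n$ so finely that $x\circ f_i$ varies by $O(\delta)$ on each simplex. Send each vertex $v$ to a point of $X$ that projects near $x(f_i(v))$, extend over skeleta, and take a simplicial approximation. We obtain $F_i:I^n\to X^{(n)}$ with
$$d\big(\pi F_i(t),x(f_i(t))\big)\le C_1\qquad\text{for all } t .$$
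Let $B_i$ be the finite set of the vertices $x(f_i(v))$.

\medskip\noindent\emph{Pushing off a compact set.}
Let $\Phi_i\subset G$ be a finite set, to be chosen below. By Proposition \ref{push}, for large $s$ the map $\Theta(F_i(\cdot),s)$ misses every closed simplex of $X$ that meets $\Phi_iQ$. A simplicial approximation $F_i':I^n\to X^{(n)}$ to this map misses $\Phi_iQ$.

For each $t$ we can therefore choose $\gamma_{i,t}\in G\setminus\Phi_i$ and $x_{i,t}\in B_i$ with
$$F_i'(t)\in\gamma_{i,t}Q,\qquad d(\gamma_{i,t}o,x_{i,t})\le C_2,\qquad d\big(x_{i,t},x(f_i(t))\big)\le C_2 .$$
Here $C_2$ does not depend on $\Phi_i$. Choose $\Phi_i$ to contain the first $i$ elements in an enumeration of $G$, together with the exceptional elements of Lemma \ref{shadows}(1) for the constant $C_2$ and each $x\in B_i$.

\medskip\noindent\emph{The new discs.}
Put $f_i'=\Psi\circ F_i'$, so that $f_i'(t)\in\gamma_{i,t}K$. Lemma \ref{shadows}(1) gives $(f_i'(t)|x_{i,t})\ge R(f_i(t))+A-C_3$. Hence
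$$(f_i'(t)|f_i(t))\ge R(f_i(t))+A-C_4 .$$
Choose $A\ge C_4+2\delta$. Then $f_i(t)$ and $f_i'(t)$ lie in a common member of $\UU$.

Suppose that the images of the $f_i'$ are not locally finite. Then, along a subsequence, there are points $t_i$ such that $f_i'(t_i)$ converges in $\EL$. By \eqref{R}, the numbers $R(f_i'(t_i))$ are bounded, and then so are the numbers $R(f_i(t_i))$. It follows that the vertices $\gamma_{i,t_i}o$ are bounded. The elements $\gamma_{i,t_i}$ leave every finite subset of $G$, so this contradicts Lemma \ref{shadows}(2).

Thus $\EL$ has the locally finite $n$-discs property, and Theorem \ref{characterization} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bers}]
We recall why the space in question is homeomorphic to $\EL$ (see also \cite{LS}). Fix the bottom conformal structure, and let $\nu^+(\varrho)$ be the top end invariant of a point $\varrho$ in the compact closure of the Bers slice.

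By \cite[Theorem 1.1]{BBCM}, if $\varrho_i\to\varrho$ and $\zeta\in\EL$, then $\nu^+(\varrho)=\zeta$ if and only if the projections of $\nu^+(\varrho_i)$ to $\CC\cup\EL$ converge to $\zeta$. Together with compactness, this shows that every $\zeta$ occurs. By the Ending Lamination Theorem \cite{ELC2} it occurs exactly once. The same equivalence shows that the resulting bijection is continuous and, again by compactness, that its inverse is continuous. The corollary now follows from Theorems \ref{gab}, \ref{spheres} and \ref{nobeling}.
\end{proof}

\end{document}
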